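\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\X}{\mathbf{X}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cP}{\mathcal{P}}
\newcommand*{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator*{\Res}{Res}

\title[$p$-adic heights of quadratic twists]{The non-vanishing of $p$-adic heights
for almost all quadratic twists of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ whose $2$-division field is not cubic, and let
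$p\geq5$ be a prime of good ordinary reduction. We prove Schneider's conjecture on the
non-degeneracy of the cyclotomic $p$-adic height for a set of quadratic twists of $E$ of
density one, and deduce the $p$-adic Birch and Swinnerton-Dyer conjecture for almost all
twists unramified at $p$. The proof counts integer points on a curve defined by the
$p$-adic sigma function. It uses the recent results \cite{O1,O2} on the classical Birch
and Swinnerton-Dyer conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A basic open question in the $p$-adic theory of elliptic curves is the following:
\emph{Can a rational point of infinite order have cyclotomic $p$-adic height zero?}

For a curve of rank one and a prime of good ordinary reduction, Schneider's conjecture
\cite{Sc} says that it cannot. In general, the conjecture asserts that the height pairing
is non-degenerate. For a curve of analytic rank one, Perrin-Riou \cite{PR} showed that this
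is equivalent to the $p$-adic $L$-function having a simple zero at $s=1$. The case of
complex multiplication was settled by transcendence methods:

\begin{thm}[\cite{Be}]
Let $E/\Q$ have complex multiplication, and let $p\geq 5$ be a prime of good ordinary
reduction. Then every point of infinite order in $E(\Q)$ has non-zero $p$-adic height.
\end{thm}

Without complex multiplication, the conjecture can be checked numerically one curve at a
time \cite{MST}. There is also work on the heights of sections of elliptic surfaces
\cite{Wu}, and on $p$-adic families of CM abelian varieties \cite{BD}. Neither applies to
the quadratic twists $E^D$ of a fixed non-CM curve, whose generators do not move in any
known algebraic or $p$-adic family.

Our approach is to count the possible exceptions. In section 3 we show that only $O(Y^2)$
twists have a non-torsion point of $p$-adic height zero and N\'eron--Tate height at most
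$Y$. For $|D|\leq T$, a generator of a rank one twist usually has height at most
$T^{1/2+o(1)}$. The count therefore gives $T^{1+o(1)}$ exceptions among roughly $T$ twists,
and everything depends on the powers of $\log T$.

We lose no such power in the count, because the sigma function has integral coefficients
and so the necessary zero estimate can be proved modulo $p$. We gain a small power in
section 4. For almost all $D$ of odd sign, $L'(E^D,1)$ is at most $(\log T)^{1/2+o(1)}$.
On the other hand, $D$ usually has many prime factors modulo which $E$ has a point of order
two. For a curve with generic $2$-torsion these make the product of the Tamagawa numbers
about $(\log T)^{\frac56\log 2}$, and $\frac56\log2=0.577\ldots$ exceeds $\frac12$. The
Birch and Swinnerton-Dyer formula turns this margin into generators of height
$o(T^{1/2})$. In section 5 we combine the two estimates to obtain the following.

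\begin{thm}\label{main}
Let $E/\Q$ be an elliptic curve with $[\Q(E[2]):\Q]\neq3$. Then all but $o(T)$ squarefree
integers $D$ with $|D|\leq T$ have the following property: for every prime $p$ of good
ordinary reduction for $E$ with $5\leq p\leq(\log T)^{1/100}$, the cyclotomic $p$-adic
height pairing on $E^D(\Q)\otimes\Q_p$ is non-degenerate.
\end{thm}

\begin{cor}\label{pbsd}
Let $E$ be as above, and fix a prime $p\geq5$ of good ordinary reduction. For a density
one set of the squarefree $D$ prime to $p$, the $p$-adic Birch and Swinnerton-Dyer
conjecture of Mazur, Tate and Teitelbaum \cite{MTT} holds for $E^D$. That is,
$$\ord_{s=1}L_p(E^D,s)=\operatorname{rank}E^D(\Q),$$
and the leading coefficient is the predicted one.
\end{cor}

Half of these twists have rank one, and they are the content of the theorem.

The argument has definite limits. It says nothing about any particular twist. It also fails
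when $\Q(E[2])$ is a cubic field, where the exponent $\frac56\log2$ drops to
$\frac23\log2<\frac12$, and we leave that case open. Finally, \cite{O1} and \cite{O2} are
recent preprints. They enter only in section 5, through Theorem \ref{bsd}. Without them,
our proof shows that the conclusion of Theorem \ref{main} fails for only $o(T)$ of the
twists which have analytic rank one and satisfy the Birch and Swinnerton-Dyer formula.

\section{Notation and Background}

\subsection{Quadratic twists}

Fix an equation $y^2=f(x)=x^3+Ax+B$ for $E$, with $A,B\in\Z$, which is minimal at every
prime $\geq5$. Put $\Delta=-16(4A^3+27B^2)$. Implied constants may depend on $E$ and on an
arbitrarily small $\epsilon>0$, but not on $p$ or $D$. The letter $\ell$ denotes a prime.

For squarefree $D$ we identify $E^D(\Q)$ with the subgroup of $E(\Q(\sqrt D))$ formed by
the origin and the points with $x\in\Q$ and $y\in\sqrt D\,\Q$. A non-torsion point of
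$E^D(\Q)$ determines $D$, as the squarefree part of $f(x)$. For a fraction in lowest terms
put $h(a/b)=\log\max(|a|,|b|)$. We normalize the N\'eron--Tate height on
$E(\overline\Q)$ so that $\hat h(P)=h(x(P))+O(1)$.

Let $\Omega_D$ be the real period of $E^D$ and let $c_\ell(E^D)$ be its Tamagawa numbers.
The model $y^2=x^3+AD^2x+BD^3$ is integral, so the N\'eron differential is a non-zero
integer multiple of its differential $dx/2y$. Hence
\begin{equation}\label{period}
\Omega_D\gg|D|^{-1/2}.
\end{equation}
If $\ell\mid D$ and $\ell\nmid\Delta$, Tate's algorithm gives reduction type $I_0^*$ and
\begin{equation}\label{tate}
c_\ell(E^D)=c(\ell):=1+\#\{x\in\F_\ell: f(x)=0\}.
\end{equation}

By Gross--Zagier and Kolyvagin \cite{GZ,Ko}, a curve of analytic rank $r\leq1$ has rank $r$
and finite Tate--Shafarevich group, and so has Selmer corank $r$. Part (a) below is
therefore a case of the main theorem of \cite{O1}. Part (b) is Goldfeld's conjecture, whose
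analogue for Selmer coranks is due to Smith \cite{Sm}.

\begin{thm}[\cite{O1,O2}]\label{bsd}
\textup{(a)} The full Birch and Swinnerton-Dyer formula holds for every elliptic curve over
$\Q$ of analytic rank at most one. In particular, if $E^D$ has analytic rank one and $P_D$
generates $E^D(\Q)$ modulo torsion, then
$$L'(E^D,1)=\frac{\Omega_D\,\hat h(P_D)\,|\Sha(E^D)|\,\prod_\ell c_\ell(E^D)}
{|E^D(\Q)_{\mathrm{tors}}|^2}.$$

\textup{(b)} Among squarefree $D$ ordered by $|D|$, the twists $E^D$ of analytic rank zero
and of analytic rank one each have density $1/2$.
\end{thm}

\subsection{The sigma function and the $p$-adic height}

Let $p\geq5$ be a prime of good ordinary reduction, and let $t=-x/y$ be the parameter of
the formal group. We need two properties of the $p$-adic sigma function of Mazur and Tate
\cite{MT} (see also \cite{BG}):
\begin{equation}\label{sigma}
\sigma\in t+t^3\Z_p[[t^2]],\qquad \sigma(2P)^2=4f(x(P))\,\sigma(P)^8 .
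\end{equation}
Put $\xi=1/x\in t^2+t^4\Z_p[[t^2]]$. Then $\Z_p[[t^2]]=\Z_p[[\xi]]$, so we may write
$$x\sigma^2=\Phi(\xi),\qquad \Phi\in1+\xi\Z_p[[\xi]].$$

The cyclotomic height $h_p$ is a quadratic form on $E(K)$ for each number field $K$, and is
compatible with extension of $K$. The height on $E^D(\Q)$ is the restriction of the one on
$E(\Q(\sqrt D))$. When $p\mid D$ we take this as its definition.

Call a fraction $a/b$ in lowest terms, with $b>0$, \emph{admissible} if every prime factor
of $p\Delta$ divides $b$. If $P\in E^D(\Q)$ and $x(P)=a/b$ is admissible, then up to a
non-zero normalizing constant
\begin{equation}\label{height}
h_p(P)=\log_p\frac{\sigma(P)^2}{b}=\log_p\frac{\Phi(b/a)}{a},
\end{equation}
where $\log_pp=0$. This is the formula of \cite[\S2]{MST} for $E$ over $\Q(\sqrt D)$. It
applies because $P$ lies in the formal group at each place dividing $p\Delta$, while $E$
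has good reduction at all other places, including the remaining divisors of $D$. At each
finite place prime to $p$, the square of the local denominator of $P$ relative to $dx/2y$
generates the same ideal as $b$. This holds whether or not our equation is minimal there.

\subsection{Twisted $L$-functions}\label{analytic}

Let $\sqrt n\,\lambda(n)$ be the coefficients of the newform attached to a fixed elliptic
curve of conductor $N$, so that $\lambda(n)\ll n^\epsilon$. For squarefree $d>0$ prime to
$2N$, put
$$L_d(s)=\sum_{n\geq1}\lambda(n)\leg nd n^{-s}.$$
This is the $L$-function of the twist by $d^*=(-1)^{(d-1)/2}d$, shifted to have centre
$\frac12$. Its conductor is $Nd^2$, and its sign is $\leg{-N}{d}$ times that of $L_1$.
Write $e(z)=e^{2\pi iz}$. We use the following standard facts.

\begin{enumerate}
\item[(A)] If $L_d$ has sign $-1$ then $L_d'(\frac12)\geq0$. This follows from the
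Gross--Zagier formula \cite{GZ}, the existence of a non-vanishing auxiliary twist
\cite{FH}, and the non-negativity of central values \cite{Gu}.
\item[(B)] $\sum_{n\leq x}\lambda(n)e(n\alpha)\ll x^{1/2}\log 2x$, uniformly in real
$\alpha$ \cite[Theorem 5.3]{Iw2}.
\item[(C)] For $\Re s\geq\frac12$ we have
$\sum_{d\leq R}|L_d(s)|^2\ll(R(1+|\Im s|))^{1+\epsilon}$. This is a consequence of
Heath-Brown's quadratic large sieve \cite{HB1}; see \cite[Corollary 2.5]{SY}, whose proof
works in any level.
\item[(D)] The symmetric square $L(s,\Sym^2)$ is entire and has polynomial growth in
vertical strips \cite{Sh}. By Rankin--Selberg theory,
$$\sum_{\ell\leq y}\frac{\lambda(\ell)^2}{\ell}=\log\log y+O(1).$$
\end{enumerate}

\section{Counting Points of Height Zero}

Throughout this section $p\geq5$ is a prime of good ordinary reduction. We shall see that
points of height zero give integer points on scalar multiples of the $p$-adic plane curve
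$$\gamma(\xi)=\bigl(\Phi(\xi),\ \xi\Phi(\xi)\bigr).$$
Write the duplication map as $x(2P)=F_1(x,1)/F_2(x,1)$, where
\begin{align*}
F_1(U,V)&=U^4-2AU^2V^2-8BUV^3+A^2V^4,\\
F_2(U,V)&=4V(U^3+AUV^2+BV^3).
\end{align*}
In the coordinate $\xi$ it is the rational function
$g(\xi)=F_2(1,\xi)/F_1(1,\xi)=4\xi+\cdots$. By \eqref{sigma} we have
$\Phi(g(\xi))=\Phi(\xi)^4F_1(1,\xi)$. With $F=(F_1,F_2)$, this says that
\begin{equation}\label{functional}
F\circ\gamma=\gamma\circ g .
\end{equation}
As $p\nmid\Delta$, the forms $F_1,F_2$ have no common zero over $\overline\F_p$ except the
origin. So $F$ is a finite self-map of the affine plane over $\overline\F_p$.

We first bound how closely an algebraic curve can follow $\gamma$ modulo $p$. The idea of
deriving such a bound from a functional equation is familiar from Mahler's method
\cite{Ni}.

\begin{lemma}\label{zero}
Let $\bar\gamma$ be the reduction of $\gamma$ modulo $p$. If $Q\in\overline\F_p[U,V]$ is
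non-zero of degree at most $k$, then $\ord_{\xi=0}Q(\bar\gamma(\xi))\leq4k^2$.
\end{lemma}

\begin{proof}
Order of vanishing and degree are additive in products, so we may assume that $Q$ is
irreducible. If $Q$ is a linear form then the order is at most $1$. Assume from now on
that the curve $Q=0$ is not a line through the origin.

We claim that $Q$ does not divide $Q\circ F$. Suppose that it does. Then $F$ induces a
non-constant self-map $\varphi$ of the smooth projective model $C$ of this curve. The
function $\pi=V/U$ on $C$ is non-constant, and $\pi\circ\varphi=g\circ\pi$. For $z\in C$
put
$$\nu(z)=-\min(\ord_zU,\ord_zV).$$
This is a bounded function on $C$, and we can fix a point $z$ with $\nu(z)>0$. Let $\rho_n$
be the ramification index at $z$ of the iterate $\varphi^n$. Since $F_1,F_2$ are quartic
forms with no non-trivial common zero,
$$\rho_n\,\nu(\varphi^n(z))=4^n\nu(z).$$
Therefore $\rho_n\to\infty$. On the other hand, $g^n\circ\xi=\xi\circ[2^n]$ on the
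reduction of $E$, where $[2^n]$ is \'etale and $\xi$ has degree two. So every ramification
index of $g^n$ is at most $2$. The identity $\pi\circ\varphi^n=g^n\circ\pi$ now shows that
$\rho_n$ is at most twice the ramification index of $\pi$ at $z$. This contradiction proves
the claim.

By B\'ezout's theorem, $\overline\F_p[U,V]/(Q,Q\circ F)$ has dimension at most $4k^2$.
Suppose that $\xi^m$ divides $Q(\bar\gamma)$. By \eqref{functional} it also divides
$(Q\circ F)(\bar\gamma)$. Substitution of $\bar\gamma$ thus defines a homomorphism
$$\overline\F_p[U,V]/(Q,Q\circ F)\longrightarrow\overline\F_p[[\xi]]/(\xi^m).$$
It is surjective because $V$ maps to $\xi+\cdots$. Hence $m\leq4k^2$.
\end{proof}

Next we apply the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form
of Heath-Brown \cite{HB2}. Masser \cite{Ma} obtained a bound of a similar shape for
rational values of the Riemann zeta function.

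\begin{lemma}\label{det}
For $H\geq1$ there are at most $64pH^2$ admissible fractions $a/b$ with $h(a/b)\leq H$ and
$\log_p(\Phi(b/a)/a)=0$.
\end{lemma}

\begin{proof}
For such a fraction $b/a\in p\Z_p$, and both $a$ and $\Phi(b/a)$ lie in $\Z_p^\times$. So
$a=\zeta\Phi(b/a)$ for some $\zeta\in\Z_p$ with $\zeta^{p-1}=1$, that is,
$$(a,b)=\zeta\,\gamma(b/a).$$
Fix $\zeta$, and let $S$ be the corresponding set of pairs $(a,b)$. Put $k=\lceil3H\rceil$.
There are $M=(k+1)(k+2)/2\leq3^k$ monomials in $U,V$ of degree at most $k$.

Evaluate these monomials at any $M$ points of $S$, and let $\Theta\in\Z$ be the determinant
of the resulting matrix. Then $|\Theta|\leq(3e^H)^{kM}$. The entries of the matrix also
have the form $G_j(\xi_i)$, with $G_j\in\Z_p[[\xi]]$ and $\xi_i\in p\Z_p$. Expand each
column in powers of $\xi$. A term can be non-zero only if the $M$ exponents chosen are
distinct, so $p^{M(M-1)/2}$ divides $\Theta$. But
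$$\frac{M-1}{2}\log p=\frac{k(k+3)}4\log p\geq\frac{3\log5}{4}\,k(H+1)>k(H+\log3),$$
and therefore $\Theta=0$.

It follows that some primitive polynomial $Q\in\Z[U,V]$ of degree at most $k$ vanishes on
$S$; this is also clear if $|S|<M$. Apply Lemma \ref{zero} to the reduction of
$Q(\zeta U,\zeta V)$. By the Weierstrass preparation theorem, the series
$Q(\zeta\gamma(\xi))\in\Z_p[[\xi]]$ has at most $4k^2$ zeros in $p\Z_p$. Thus
$|S|\leq4k^2\leq64H^2$, and we sum over $\zeta$.
\end{proof}

\begin{prop}\label{count}
For $Y\geq1$, the number of squarefree $D$ for which $E^D(\Q)$ contains a non-torsion point
$P$ with $\hat h(P)\leq Y$ and $h_p(P)=0$ is $O(p^9Y^2)$.
\end{prop}

\begin{proof}
For $\ell\mid\Delta$, let $K_\ell$ be the compositum of the quadratic extensions of
$\Q_\ell$. The origin and the points with non-integral $x$-coordinate form an open subgroup
of the compact group $E(K_\ell)$. Let $m_0$ be the product of the indices of these
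subgroups, and put $m=m_0|E(\F_{p^2})|\ll p^2$.

If $P$ is as in the statement, then $x(mP)$ is admissible, $h_p(mP)=0$, and
$h(x(mP))\ll p^4Y$. Since $x(mP)$ determines $D$, the bound follows from \eqref{height} and
Lemma \ref{det}.
\end{proof}

\section{Estimating Tamagawa Numbers and Central Derivatives}

We now bound the two factors in the Birch and Swinnerton-Dyer formula which contribute
powers of $\log T$. Let $\tau$ be the average, over the Galois group of $f$, of the
logarithm of one plus the number of fixed roots. Explicitly,
\begin{equation}\label{tau}
\tau=2\log2,\quad\tfrac32\log2,\quad\tfrac23\log2,\quad\tfrac56\log2
\end{equation}
when $[\Q(E[2]):\Q]=1,2,3,6$ respectively. The effect of Tamagawa numbers in twist families
is studied in \cite{DR} and \cite{RS}, and these four constants appear in the latter.

\begin{lemma}\label{tamagawa}
For all but $o(T)$ squarefree $D$ with $|D|\leq T$, we have
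$\prod_\ell c_\ell(E^D)\geq(\log T)^{\tau-\epsilon}$.
\end{lemma}

\begin{proof}
By \eqref{tate}, the logarithm of the product is at least
$\sum_{\ell\mid D,\,\ell\nmid\Delta}\log c(\ell)$. Chebotarev's theorem gives
$$\sum_{\ell\leq T,\ \ell\nmid\Delta}\frac{\log c(\ell)}{\ell}=(\tau+o(1))\log\log T .$$
By the Tur\'an--Kubilius inequality, the difference between these two sums has mean square
$O(\log\log T)$ over $|D|\leq T$. Now apply Chebyshev's inequality.
\end{proof}

\begin{prop}\label{derivative}
There are only $o(T)$ squarefree $D$ with $|D|\leq T$ for which $E^D$ has sign $-1$ and
$L'(E^D,1)>(\log T)^{1/2+\epsilon}$.
\end{prop}

This is the odd analogue of a weak form of a theorem of Radziwi\l\l\ and Soundararajan
\cite{RS}, and we follow their method. Hua \cite{Hu} has treated the derivatives attached
to Heegner discriminants. As we need every congruence class of $D$, we give the proof. It
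occupies the rest of the section.

Write $D=D_0d^*$, where $D_0\mid\Delta$ and $d>0$ is prime to $\Delta$. Put $q=8|\Delta|$.
We may fix $D_0$ and a reduced class $d\equiv r\pmod q$, with $r>0$. We use the notation of
\S\ref{analytic} for the curve $E^{D_0}$, so that $L'(E^D,1)=L_d'(\frac12)$. The sign of
$L_d$ depends only on $r$, and we assume that it is $-1$. All sums over $d$ below are
restricted to this class. Fix a smooth function $w\geq0$ supported in $[\frac12,3]$, with
$w\geq1$ on $[1,2]$, and put $\tilde w(s)=\int w(x)x^s\,dx$.

Let $\kappa(s)=2\Gamma(1+s)(\sqrt N/2\pi)^s$, and define
$$W(y)=\frac1{2\pi i}\int_{(2)}\kappa(s)y^{-s}\frac{ds}{s^2},\qquad
\cA(d)=\sum_{n\geq1}\frac{\lambda(n)}{\sqrt n}\leg nd W\Bigl(\frac nd\Bigr).$$
For squarefree $d$, the functional equation gives $L_d'(\frac12)=\cA(d)$. Moving the
contour shows that $y^iW^{(i)}(y)\ll_{i,c}y^{-c}$ for every $c>0$.

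Main terms are most easily written with a random model for the symbols $\leg{\ell}{d}$. For
$\ell\mid q$ put $\X(\ell)=\leg\ell r$. For $\ell\nmid q$, let the $\X(\ell)$ be
independent, equal to $0$ with probability $1/(\ell+1)$, and otherwise equally likely to be
$1$ or $-1$. Extend $\X$ completely multiplicatively. For $u$ prime to $q$, set
$$Z_u(s)=\sum_{n\geq1}\frac{\lambda(n)\,\EE[\X(nu)]}{n^{1/2+s}}
=\prod_\ell\EE\bigl[\X(\ell)^{\ord_\ell u}\,\mathbf L_\ell(s)\bigr],\qquad
\mathbf L_\ell(s)=\sum_{i\geq0}\frac{\lambda(\ell^i)\X(\ell)^i}{\ell^{i(1/2+s)}}.$$
For $\ell\nmid q$ and $\Re s\geq-\frac18$ we have
\begin{equation}\label{euler}
\EE[\mathbf L_\ell(s)]=1+\frac{\lambda(\ell)^2-1}{\ell^{1+2s}}+O(\ell^{-3/2}).
\end{equation}
So in this half-plane $Z_u(s)$ is $L(1+2s,\Sym^2)$ times a holomorphic function of size
$O(u^\epsilon)$.

The next lemma is a twisted form of the first moment computed by Iwaniec \cite{Iw1}.

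\begin{lemma}\label{moment}
There is a constant $C>0$ such that, for all $u\leq T^{1/100}$ prime to $q$,
$$\sum_d\mu^2(d)\,w\Bigl(\frac dT\Bigr)\leg ud\cA(d)
=CT\Res_{s=0}\frac{\kappa(s)\tilde w(s)T^sZ_u(s)}{s^2}+O(T^{1-1/200}).$$
\end{lemma}

\begin{proof}
Put $\eta=1/100$, and insert $\mu^2(d)=\sum_{k^2\mid d}\mu(k)$.

We first discard the terms with $k>T^\eta$. For these $d=d_0v^2$, with $d_0$ squarefree and
$v>T^\eta$. The Dirichlet series underlying $\cA(d)$ is $L_{d_0}$ with the Euler factors at
$v$ removed. Moving the contour to $\Re s=\epsilon$ gives
$$\cA(d)\ll T^{2\epsilon}\int_{-\infty}^{\infty}
|L_{d_0}(\tfrac12+\epsilon+it)|\,e^{-|t|}\,dt .$$
By (C) and Cauchy--Schwarz, these terms contribute
$\ll\sum_{v>T^\eta}T^{1+4\epsilon}v^{-2}\ll T^{1-\eta+4\epsilon}$.

Now let $k\leq T^\eta$ and $d=k^2m$. Factor $nu=n_0n'$, where $n'$ is the part of $nu$
prime to $q$. Only $k$ prime to $qn'$ contribute. By quadratic reciprocity,
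$\leg{nu}{d}=\pm\X(n_0)\leg{m}{n'}$. Here the sign depends only on $n'$ modulo $4$, and it
is $+$ if $n'\equiv1\pmod4$. Put
$$\Psi_n(x)=w(x)W\Bigl(\frac n{Tx}\Bigr),\qquad
G(j,n')=\sum_{z\bmod n'}\leg z{n'}e\Bigl(\frac{jz}{n'}\Bigr).$$
Poisson summation over the $m$ with $k^2m\equiv r\pmod q$ gives
\begin{equation}\label{poisson}
\sum_m\leg m{n'}\Psi_n\Bigl(\frac{k^2m}T\Bigr)
=\frac{T}{k^2qn'}\leg q{n'}\sum_{j\in\Z}
e\Bigl(\frac{jr\,\overline{k^2n'}}q\Bigr)G(j,n')\,
\widehat\Psi_n\Bigl(\frac{jT}{k^2qn'}\Bigr),
\end{equation}
where the bar denotes the inverse modulo $q$. Integration by parts shows that, for $n\geq1$
and every $c>0$,
\begin{equation}\label{decay}
\widehat\Psi_n(\theta),\quad\theta\,\partial_\theta\widehat\Psi_n(\theta),\quad
n\,\partial_n\widehat\Psi_n(\theta)\ \ll_c\ T^\epsilon(1+n/T)^{-c}(1+|\theta|)^{-c}.
\end{equation}

\emph{The terms with $j=0$.} Here $G(0,n')$ equals $\phi(n')$ if $n'$ is a square, and
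vanishes otherwise. We can therefore extend the sum to all $k$ at a cost of
$O(T^{1-\eta+4\epsilon})$. Moreover,
$$\frac{\phi(n')}{qn'}\sum_{(k,qn')=1}\frac{\mu(k)}{k^2}
=C\prod_{\ell\mid n'}\frac\ell{\ell+1},\qquad
C=\frac1q\prod_{\ell\nmid q}(1-\ell^{-2}),$$
and the product over $\ell\mid n'$ equals $\EE[\X(n')]$ when $n'$ is a square. So these
terms give
$$\frac{CT}{2\pi i}\int_{(2)}\kappa(s)\tilde w(s)T^sZ_u(s)\frac{ds}{s^2}.$$
By (D) we may move the contour to $\Re s=-\frac18$. This yields the stated residue, with an
error $O(T^{7/8+\epsilon})$.

\emph{The terms with $j\neq0$.} By \eqref{decay}, we may restrict to
$T^{1-5\eta}\leq n\leq T^{1+\eta}$ and $|j|\leq qT^{5\eta}$ at a cost of $O(1)$. Fix $k$
and $j$, and put $R=qku|j|\ll T^{7\eta}$. Write $n=n_1n_2$, where $n_1$ is the part of $n$
prime to $R$. Then $n'=n_1n_2'$, with $n_2'$ independent of $n_1$. We have
$$G(j,n')=\pm\,G(j,n_1)\,G(j,n_2'),\qquad
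G(j,n_1)=\varepsilon_{n_1}\mu^2(n_1)\leg j{n_1}\sqrt{n_1}.$$
For fixed $n_2$, the sign and the factor $\varepsilon_{n_1}\in\{1,i\}$ depend only on $n_1$
modulo $4$. Since $|G(j,n_2')|\leq n_2'$, formula \eqref{poisson} shows that the terms with
given $k,j,n_2$ contribute at most
\begin{equation}\label{piece}
\frac{T|\lambda(n_2)|}{k^2\sqrt{n_2}}\,
\Biggl|\sum_{n_1}\frac{\mu^2(n_1)\lambda(n_1)\psi(n_1)}{n_1}\,
\widehat\Psi_{n_1n_2}\Bigl(\frac{jT}{k^2qn_1n_2'}\Bigr)\Biggr|.
\end{equation}
Here $\psi$ has period $R$ and $|\psi|\leq1$, and $n_1$ runs over an interval on which
$n_1\geq T^{1-5\eta}/n_2$.

Detect residue classes and divisibility by additive characters. Then (B) and the trivial
bound give
$$\sum_{n\leq x,\ v^2\mid n}\lambda(n)\psi(n)
\ll\min\bigl(Rx^{1/2+\epsilon},\,x^{1+\epsilon}v^{-2}\bigr).$$
Summing against $\mu(v)$, we find that
$\sum_{n\leq x}\mu^2(n)\lambda(n)\psi(n)\ll Rx^{4/5}$. By partial summation and
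\eqref{decay}, the quantity \eqref{piece} is thus
$$\ll k^{-2}R\,T^{4/5+\eta+\epsilon}\,|\lambda(n_2)|\,n_2^{-3/10}.$$
Every prime factor of $n_2$ divides $R$, so the sum over $n_2$ costs a factor
$O(R^\epsilon)$. Summing over $j$ and $k$ leaves $O(T^{4/5+13\eta+2\epsilon})$, which is
acceptable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{derivative}]
By dyadic decomposition it is enough to treat $T\leq d\leq2T$. Put
$$\Lambda=\log\log T,\qquad y=T^{1/\Lambda^3},\qquad J=2\lfloor\Lambda^2\rfloor .$$
Let $S$ be the set of primes in $(y_0,y]$, where $y_0>q$ is a large constant. Define
$$\cP(d)=\sum_{\ell\in S}\frac{\lambda(\ell)}{\sqrt\ell}\leg\ell d,\qquad
\cM(d)=\sum_{i=0}^J\frac{(-\cP(d))^i}{i!}.$$
Let $\cP$ and $\cM$ be the same expressions with $\X(\ell)$ in place of $\leg\ell d$. A
Taylor polynomial of the exponential of even degree is positive on the real line. So in
both settings
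\begin{equation}\label{taylor}
\cM>0,\qquad|\cM-e^{-\cP}|\leq4^{-J}e^{4|\cP|}.
\end{equation}

The function $\cM(d)$ is a linear combination of symbols $\leg ud$ with
$u\leq y^J=T^{o(1)}$, and the absolute values of the coefficients sum to at most
$T^{o(1)}$. Apply Lemma \ref{moment} to each term, and write the residue as an integral
over the circle $|s|=1/\log T$. This gives
\begin{equation}\label{mollified}
\sum_d\mu^2(d)\,w\Bigl(\frac dT\Bigr)\cM(d)L_d'(\tfrac12)
\ll T+T\log T\max_{|s|=1/\log T}|Z(s)|,
\end{equation}
where, by independence,
$$Z(s)=\EE\Bigl[\cM\prod_{\ell\in S}\mathbf L_\ell(s)\Bigr]\cdot
\frac{Z_1(s)}{\prod_{\ell\in S}\EE[\mathbf L_\ell(s)]}.$$
On the circle we have $\ell^{-s}=1+O(\log\ell/\log T)$ for $\ell\in S$. So the second
factor is $O(1)$, by \eqref{euler} and (D).

For the first factor, start from
$$\log\mathbf L_\ell(s)=\frac{\lambda(\ell)\X(\ell)}{\ell^{1/2+s}}
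+\frac{(\lambda(\ell)^2-2)\X(\ell)^2}{2\ell^{1+2s}}+O(\ell^{-3/2}).$$
For real $\beta$ with $|\beta|\leq4$ this gives
$$\EE\bigl[e^{\beta\lambda(\ell)\X(\ell)/\sqrt\ell}\,|\mathbf L_\ell(s)|\bigr]
=1+\frac{(\beta+1)^2\lambda(\ell)^2+\lambda(\ell)^2-2}{2\ell}
+O\Bigl(\ell^{-3/2}+\frac{\log\ell}{\ell\log T}\Bigr).$$
Multiplying over $S$ and using (D), we obtain
$$\EE\Bigl[e^{\beta\cP}\prod_{\ell\in S}|\mathbf L_\ell(s)|\Bigr]
\ll(\log y)^{((\beta+1)^2-1)/2}.$$
Take $\beta=-1$ and $\beta=\pm4$. By \eqref{taylor},
$$Z(s)\ll(\log y)^{-1/2}+4^{-J}(\log y)^{12}\ll(\log y)^{-1/2}.$$
Hence the left side of \eqref{mollified} is $O(T(\log T)^{1/2}\Lambda^{3/2})$. All of its
terms are non-negative, by (A) and \eqref{taylor}.

Finally, the sum of $\cP(d)^2$ over all odd $d\leq2T$ is $O(T\Lambda+y^4)$. Indeed, for
$\ell\neq\ell'$ the sum of $\leg{\ell\ell'}{d}$ over these $d$ is $O(\ell\ell')$. So
$|\cP(d)|\leq\Lambda^{2/3}$ for all but $o(T)$ of them, and in that case
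$\cM(d)\geq\frac12e^{-\Lambda^{2/3}}$ by \eqref{taylor}. The number of squarefree
$d\in[T,2T]$ in our class with $L_d'(\frac12)>(\log T)^{1/2+\epsilon}$ is therefore at most
$$o(T)+O\bigl(T\Lambda^{3/2}e^{\Lambda^{2/3}-\epsilon\Lambda}\bigr)=o(T).$$
This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{bsd}(b), all but $o(T)$ of the twists with $|D|\leq T$ have analytic rank
zero or one. In analytic rank zero the group $E^D(\Q)$ is finite and there is nothing to
prove. In analytic rank one, the pairing is non-degenerate exactly when $h_p(P_D)\neq0$.

The torsion subgroups of the $E^D(\Q)$ have bounded order, and $|\Sha(E^D)|\geq1$. So
Theorem \ref{bsd}(a) and \eqref{period} give
$$\hat h(P_D)\ll\frac{T^{1/2}\,L'(E^D,1)}{\prod_\ell c_\ell(E^D)}.$$
Discard the $o(T)$ exceptions to Lemma \ref{tamagawa} and Proposition \ref{derivative}. For
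the remaining twists the right side is at most $T^{1/2}(\log T)^{1/2-\tau+2\epsilon}$.
Since $\Q(E[2])$ is not cubic, \eqref{tau} shows that $\tau\geq\frac56\log2>0.577$. Taking
$\epsilon=0.001$, we get for large $T$
$$\hat h(P_D)\leq Y:=T^{1/2}(\log T)^{-7/100}.$$

By Proposition \ref{count}, the number of these $D$ with $h_p(P_D)=0$ for at least one
prime $p$ as in the theorem is
$$\ll\sum_{p\leq(\log T)^{1/100}}p^9Y^2\ll T(\log T)^{10/100-14/100}=o(T).$$
The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pbsd}]
Let $p\nmid D$. Then $E^D$ has good ordinary reduction at $p$. Its unit root $\alpha$ has
complex absolute value $\sqrt p$, so $\alpha\neq1$. If $E^D$ has analytic rank zero, the
interpolation formula gives
$$L_p(E^D,1)=(1-\alpha^{-1})^2\,\frac{L(E^D,1)}{\Omega_D}\neq0 .$$
If it has analytic rank one, then $L_p(E^D,1)=0$. With the standard normalization of $h_p$,
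Perrin-Riou's theorem \cite{PR} gives
$$L_p'(E^D,1)=(1-\alpha^{-1})^2\,\frac{L'(E^D,1)}{\Omega_D\,\hat h(P_D)}\,h_p(P_D).$$
By Theorem \ref{main}, this is non-zero outside a set of $D$ of density zero. Together with
Theorem \ref{bsd}(b), this proves the assertion about the order of vanishing.

In both cases, Theorem \ref{bsd}(a) identifies the displayed fraction with
$$\frac{|\Sha(E^D)|\,\prod_\ell c_\ell(E^D)}{|E^D(\Q)_{\mathrm{tors}}|^2}.$$
This gives the leading coefficient predicted in \cite{MTT}.
\end{proof}

\end{document}
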